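\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm(\arabic*),leftmargin=*}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\car}{char}

\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
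\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Automorphisms fixing a variable]{Automorphisms fixing a variable do not generate the automorphism group of the affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture going back to Shpilrain asserts that every automorphism of $\A^n$ is a composition of affine automorphisms and of automorphisms that fix the last coordinate. We disprove it for each $n\ge 4$, over every field. The conjecture remains false if one allows all conjugates of these automorphisms, all automorphisms that preserve a coordinate projection, and all automorphisms of dynamical degree one: they all lie in the kernel of a homomorphism from $\Aut(\A^n)$ onto a free abelian group of infinite rank. We also give an explicit variable of $\A^4$ that is not a component of any element of this kernel.
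\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The results}
Throughout, $\kk$ is an arbitrary field and $\A^n$ is the affine space over $\kk$ with coordinates $x_1,\ldots,x_n$. We write an element of its automorphism group $\Aut(\A^n)$ as a tuple $g=(g_1,\ldots,g_n)$ of polynomials, and set $\deg(g)=\max_i\deg(g_i)$. A polynomial is a \emph{variable} if it is a component of an automorphism.

By the theorem of Jung and van der Kulk \cite{Jung,Kulk}, every automorphism of $\A^2$ is \emph{tame}, i.e.~a composition of affine and triangular automorphisms. Shestakov and Umirbaev \cite{SU} proved that Nagata's automorphism of $\A^3$ is not tame if $\car(\kk)=0$, and Kuroda \cite{Kur26} recently extended this to $\car(\kk)\ge 7$. Nagata's automorphism fixes a coordinate, however. This suggests replacing the tame group with the group
\[
\Sh(\A^n)=\big\langle\, g\in \Aut(\A^n) \ \big|\ \deg(g)=1 \text{ or } g_n=x_n \,\big\rangle .
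\]
It contains the tame group, the whole of $\Aut(\A^{n-1})$, and every family of automorphisms of $\A^{n-1}$ parametrised by the line.

\begin{conjecture*}[Shpilrain]
For each $n$, one has $\Aut(\A^n)=\Sh(\A^n)$.
\end{conjecture*}

Shpilrain posed this as a problem over $\CC$ \cite[Problem~2, p.~16]{FR}. Maubach and Poloni state it over any field, in their list of conjectural generating sets of $\Aut(\A^n)$, and raise the question whether $\Sh(\A^n)$ is a normal subgroup \cite[\S4.2, Conjecture~4]{MP}. As they report, Shpilrain suggested that counterexamples might come from Freudenburg's $\Ga$-actions without invariant variables. Our main result is the following.

\begin{theorem}\label{thm:main}
For each field $\kk$ and each $n\ge 4$, we have $\Sh(\A^n)\neq\Aut(\A^n)$. The subgroup $\Sh(\A^n)$ is not normal, and its normal closure has infinite index in $\Aut(\A^n)$.
\end{theorem}

The other generating sets proposed in \cite[\S4]{MP} consist of linear, linearisable, exponential or, most generally, locally finite automorphisms \cite{FM}. For each of these the \emph{dynamical degree}
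\[
\lambda(g)=\lim_{i\to\infty}\deg(g^i)^{1/i}
\]
is equal to $1$. Adding all of them to $\Sh(\A^n)$ does not repair the conjecture:

\begin{theorem}\label{thm:hom}
For each field $\kk$ and each $n\ge 4$, there is a surjective homomorphism $\chi$ from $\Aut(\A^n)$ to a free abelian group of countably infinite rank, such that $\chi(g)=0$ in each of the following cases:
\begin{enumerate}
\item\label{hom1} $g^*$ preserves $\kk[x_1,\ldots,x_j]$ for some $j\in\{1,\ldots,n-1\}$;
\item\label{hom2} $g^*$ preserves the ring of invariants of a non-trivial $\Ga$-action on $\A^n$;
\item\label{hom3} $\lambda(g)=1$.
\end{enumerate}
\end{theorem}

The counterexamples are explicit. In dimension $4$ we obtain:

\begin{theorem}\label{thm:explicit}
Let $N\ge 2$ be an integer that is non-zero in $\kk$. In $\kk[x,y,z,w]$, set
\[
f_1=xz-y^2,\qquad f_2=x^5+2x^2yf_1+zf_1^2,\qquad c=f_1f_2 .
\]
Then
\[
w+c(1+c)\big((1+c)^2(x^3+yf_1)+w^N\big)
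\]
is a variable, and $\chi(g)\ne0$ for each $g\in\Aut(\A^4)$ that has it as a component.
\end{theorem}

An automorphism outside $\Sh(\A^n)$ is in particular not tame, and the existence of non-tame automorphisms for $n\geq 4$ is listed as open in \cite[\S1]{Kur26}. Non-tameness alone says nothing about the conjecture, as Nagata's automorphism shows. We do not treat the case $n=3$ of the conjecture; see Remark~\ref{rem:three}.

The closest published analogues of Theorem~\ref{thm:hom} concern birational maps. Blanc, Lamy and Zimmermann \cite{BLZ} used homomorphisms to $\ZZ/2\ZZ$ to show that the complex Cremona group of rank $n\ge3$ is not generated by linear and Jonqui\`eres maps. Lin and Shinder \cite{LS} obtained homomorphisms from Cremona groups to $\ZZ$ by a signed count of exceptional divisors. Our $\chi$ is also a signed count, but of degree functions on the polynomial ring.

\subsection{Outline of the article}
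Suppose that $B=\kk[x_1,\ldots,x_n]$ has a subring $R$ with fraction field $K$ such that $K\otimes_RB=K[u,v]$. The total degree in $u,v$ is then a degree function $\nu$ on $B$, which we call \emph{planar}. We call it \emph{rigid} if each $\Ga$-action on the graded ring $\gr_\nu B$ fixes the part of degree zero. In Section~\ref{sec:planar} we show that, for a rigid $\nu$, the leading forms of the invariants of any $\Ga$-action on $\A^n$ are multiples of powers of a single linear form in $u,v$. Each $\Ga$-action thus has a \emph{direction} at $\nu$. The main point is that two given actions have the same direction at all but finitely many rigid $\nu$ (Proposition~\ref{prop:finite}). Counting the exceptions with signs gives homomorphisms $\Aut(\A^n)\to\ZZ$, which we study in Section~\ref{sec:hom}.

Two actions with a common invariant of positive degree have the same direction. Hence, if $\nu$ is positive on \emph{every} variable of $B$, an automorphism that fixes a variable contributes nothing to the count. In Section~\ref{sec:example} we construct rigid planar degrees with this property, together with automorphisms for which the count is non-zero. The three theorems are proven in \S\ref{sec:proofs}.

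Several ingredients come from earlier work. Passing from a $\Ga$-action to one on an associated graded ring is Makar-Limanov's method \cite{ML}, available in all characteristics by \cite{DHM,Cra}; in the plane, the study of leading forms of invariants goes back to Rentschler \cite{Ren}. Lemma~\ref{lem:monotone} and Proposition~\ref{prop:finite} are analogues of Behrstock's inequality \cite{Beh} and of the finiteness axiom of Bestvina, Bromberg and Fujiwara \cite{BBF}. The polynomials $f_1,f_2$ are the invariants of Freudenburg's action of rank three on $\A^3$ \cite{Fre}; see \cite[\S4]{Kur22} for arbitrary characteristic. The plane automorphisms of \S\ref{sec:alpha} belong to the class studied in \cite{Rus,Sat,DY,EV}.

\subsection{Conventions}
We write $B=\kk[x_1,\ldots,x_n]$ with $n\ge4$, and work with the group $\Aut(B)$ of $\kk$-algebra automorphisms. The map $g\mapsto g^*$ is an anti-isomorphism $\Aut(\A^n)\to\Aut(B)$, which we use to transfer degrees, subgroups and homomorphisms to abelian groups. An automorphism \emph{preserves} a subring if it maps it onto itself.

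A \emph{degree function} on a $\kk$-domain $D$ is a map $\nu\colon D\to\QQ\cup\{-\infty\}$ that takes the value $-\infty$ only at $0$, vanishes on $\kk^*$, and satisfies $\nu(ff')=\nu(f)+\nu(f')$ and $\nu(f+f')\le\max(\nu(f),\nu(f'))$. The associated graded ring $\gr_\nu D$ is a domain, and $\bar f\in\gr_\nu D$ denotes the leading form of $f\in D$. If $\fp$ is a prime ideal of a subring $R\subseteq B$, then $B_\fp=(R\setminus\fp)^{-1}B$.

\section{Planar degrees and actions of the additive group}\label{sec:planar}

\subsection{Exponential maps}
An \emph{exponential map} of a $\kk$-domain $D$ is the comorphism of a $\Ga$-action. It is thus a homomorphism of $\kk$-algebras
\[
\varphi=\varphi_T\colon D\to D[T],\qquad f\mapsto \sum_{i\ge0}\varphi^{(i)}(f)T^i,
\]
with $\varphi^{(0)}=\mathrm{id}$ and $\varphi_S\circ\varphi_T=\varphi_{S+T}$, where $\varphi_S(T)=T$. We write $D^\varphi$ for its ring of invariants and $\deg_\varphi(f)=\deg_T\varphi(f)$. We say that $\varphi$ is \emph{non-trivial} if $D^\varphi\ne D$. The following facts are classical. For the first two, which do not require $D$ to be finitely generated, see \cite[\S2]{Cra}. The third is the theorem of Rentschler \cite{Ren} and Miyanishi \cite{Miy}.

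\begin{lemma}\label{lem:classical}
Let $\varphi$ be a non-trivial exponential map of a $\kk$-domain $D$.
\begin{enumerate}
\item\label{cl1} The ring $D^\varphi$ is factorially closed: if $ff'\in D^\varphi\setminus\{0\}$, then $f,f'\in D^\varphi$.
\item\label{cl2} The localisation $(D^\varphi\setminus\{0\})^{-1}D$ is a polynomial ring in one variable over the field $\Frac(D^\varphi)$.
\item\label{cl3} If $\kk$ is algebraically closed and $D=\kk[x,y]$, then $D^\varphi=\kk[h]$ for a variable $h$ of $D$.
\end{enumerate}
\end{lemma}

We denote by $\cA$ the set of all rings $B^\varphi$, where $\varphi$ is a non-trivial exponential map of $B$. Each of them has transcendence degree $n-1$ over $\kk$. The group $\Aut(B)$ acts on $\cA$, and any $n-1$ of the coordinates generate an element of $\cA$.

\subsection{The direction of an action}

\begin{definition}
A \emph{chart} of $B$ is a triple $(K;u,v)$, where $K$ is a field with $\kk\subseteq K\subseteq\Frac(B)$ and $u,v\in B$ are algebraically independent over $K$, such that
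\[
B\subseteq K[u,v]\qquad\text{and}\qquad K=\Frac(B\cap K).
\]
A \emph{weighted degree} of the chart is the restriction to $B$ of the degree on $K[u,v]$ given by positive rational weights of $u$ and $v$, the elements of $K^*$ having degree $0$. If both weights are $1$, we call it a \emph{planar degree}.
\end{definition}

Let $\nu$ be a weighted degree of $(K;u,v)$ and let $R=B\cap K=\{f\in B\mid\nu(f)\le0\}$. Then $R$ is the part of degree zero of $\gr_\nu B$, and
\[
(R\setminus\{0\})^{-1}B=K[u,v],\qquad (R\setminus\{0\})^{-1}\gr_\nu B=K[\bar u,\bar v].
\]
In particular, $\nu$ determines $R$ and $K$; we write $R_\nu$ and $K_\nu$ when needed. The field $K$ has transcendence degree $n-2$ over $\kk$ and is algebraically closed in $\Frac(B)=K(u,v)$.

The next lemma is the homogenisation theorem of \cite{DHM,Cra}. We include the proof because we do not assume that $\gr_\nu B$ is finitely generated.

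\begin{lemma}\label{lem:homog}
Let $\nu$ be a weighted degree of a chart and let $\varphi$ be a non-trivial exponential map of $B$. There is a non-trivial exponential map $\bar\varphi$ of $\gr_\nu B$ such that $\deg_{\bar\varphi}(\bar f)\le\deg_\varphi(f)$ for each $f\in B\setminus\{0\}$.
\end{lemma}

\begin{proof}
Choose non-zero $a_1,\ldots,a_l\in R$ that generate the field $K$ over $\kk$, and let $E=\{a_1,\ldots,a_l,u,v\}$. Since $E$ generates the field $\Frac(B)$, it is not contained in $B^\varphi$. Hence
\[
\rho=\max\Big\{\frac{\nu(\varphi^{(i)}(e))-\nu(e)}{i}\ \Big|\ e\in E,\ i\ge1\Big\}
\]
is a rational number. We extend $\nu$ to a degree function on $B[T]$ by $\nu(\sum b_iT^i)=\max_i(\nu(b_i)-i\rho)$. Then $\gr_\nu(B[T])=(\gr_\nu B)[T]$, and $\nu(\varphi(e))=\nu(e)$ for each $e\in E$.

Let $P=\sum P_{ij}u^iv^j\neq0$ with $P_{ij}\in\kk[a_1,\ldots,a_l]$. As $\nu(\varphi(P_{ij}))\le0$, we have $\nu(\varphi(P))\le\nu(P)$. Equality holds, since the constant term of $\varphi(P)$ is $P$. Each non-zero $f\in B$ is a quotient of two such elements, so $\nu(\varphi(f))=\nu(f)$. Therefore $\varphi$ induces a homomorphism $\bar\varphi\colon\gr_\nu B\to(\gr_\nu B)[T]$, given by
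\[
\bar\varphi(\bar f)=\sum_{i\,:\ \nu(\varphi^{(i)}(f))-i\rho=\nu(f)}\overline{\varphi^{(i)}(f)}\;T^i .
\]
This formula gives the inequality, and $\bar\varphi$ is non-trivial by the choice of $\rho$. If $S$ also has degree $-\rho$, none of the maps occurring in the identities $\varphi^{(0)}=\mathrm{id}$ and $\varphi_S\circ\varphi_T=\varphi_{S+T}$ increases degrees, so these identities pass to the graded rings.
\end{proof}

\begin{definition}
Let $\nu$ be a planar degree, with chart $(K;u,v)$.
\begin{enumerate}
\item We call $\nu$ \emph{rigid} if each exponential map of $\gr_\nu B$ fixes $R_\nu$ pointwise.
\item A \emph{direction} at $\nu$ is a one-dimensional $K$-subspace of $K\bar u\oplus K\bar v$.
\item An element $f\in B\setminus R_\nu$ \emph{has direction} $L$ if $\bar f\in K^*\ell^{\,\nu(f)}$ for a generator $\ell$ of $L$. If $\nu(f)=1$, then $f$ has a direction, which we denote by $[f]$.
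\end{enumerate}
\end{definition}

These notions depend only on $\nu$, since $K\bar u\oplus K\bar v$ is the part of degree one of $(R_\nu\setminus\{0\})^{-1}\gr_\nu B$. An element has at most one direction.

\begin{proposition}\label{prop:direction}
Let $\nu$ be a rigid planar degree, let $\varphi$ be a non-trivial exponential map of $B$ and let $A=B^\varphi$.
\begin{enumerate}
\item\label{dir1} There is a unique direction $\sigma_\nu(A)$ at $\nu$ such that each element of $A\setminus R_\nu$ has direction $\sigma_\nu(A)$.
\item\label{dir2} If $f\in B\setminus R_\nu$ has a direction different from $\sigma_\nu(A)$, then $\deg_\varphi(f)\ge\nu(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By rigidity, the map $\bar\varphi$ of Lemma~\ref{lem:homog} extends to a non-trivial $K$-linear exponential map $\psi$ of $K[\bar u,\bar v]$, which fixes the leading forms of all elements of $A$. Comparing transcendence degrees gives $A\not\subseteq R_\nu$, so $\psi$ fixes a non-zero binary form of positive degree. Over an algebraic closure of $K$, it then fixes the linear factors of this form (Lemma~\ref{lem:classical}\ref{cl1}). Being fixed is a $K$-linear condition, so $\psi$ fixes some non-zero $\ell_1\in K\bar u\oplus K\bar v$.

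Complete $\ell_1$ to a basis $\ell_1,\ell_2$. As $\psi$ is non-trivial, $e=\deg_\psi(\ell_2)\ge1$, and
\[
\deg_\psi(P)=e\cdot\deg_{\ell_2}(P)\qquad\text{for each }P\in K[\ell_1,\ell_2]\setminus\{0\}.
\]
The invariants of $\psi$ are thus $K[\ell_1]$, which gives \ref{dir1} with $\sigma_\nu(A)=K\ell_1$. For $f$ as in \ref{dir2}, we have $\deg_{\ell_2}(\bar f)=\nu(f)$, whence $\deg_\varphi(f)\ge\deg_\psi(\bar f)\ge\nu(f)$.
\end{proof}

\begin{corollary}\label{cor:common}
Let $\nu$ be a rigid planar degree and let $A,A'\in\cA$. If $A\cap A'\not\subseteq R_\nu$, then $\sigma_\nu(A)=\sigma_\nu(A')$.\qed
\end{corollary}

The group $\Aut(B)$ acts on planar degrees by $g\nu=\nu\circ g^{-1}$. This action preserves rigidity, sends directions at $\nu$ to directions at $g\nu$, and satisfies $\sigma_{g\nu}(gA)=g\,\sigma_\nu(A)$.

\subsection{Comparing two planar degrees}
Each direction comes from an action. Indeed, let $L$ be a direction at a planar degree $\nu$. After a linear change of $u,v$ over $K$ and after clearing denominators, we have a chart $(K;u,v)$ of $\nu$ with $L=[v]$. We set
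\[
A_{\nu,L}=B\cap K[v]\qquad\text{and}\qquad\delta_{\nu,L}(f)=\deg_u(f).
\]
These do not depend on the chart, as two such charts differ by a triangular affine change of coordinates over $K$. Since $B$ is finitely generated and $K[u,v]=(R_\nu\setminus\{0\})^{-1}B$, there is $a\in R_\nu\setminus\{0\}$ such that the $K[v]$-algebra map $u\mapsto u+aT$ sends $B$ into $B[T]$. Its restriction is an exponential map $\varphi$ of $B$ with
\begin{equation}\label{eq:transl}
B^\varphi=A_{\nu,L}\qquad\text{and}\qquad\deg_\varphi=\delta_{\nu,L}.
\end{equation}
If $f$ has direction $L$, its only monomial of degree $\nu(f)$ is $v^{\nu(f)}$. Hence
\begin{equation}\label{eq:drop}
\delta_{\nu,L}(f)<\nu(f)\qquad\text{for each $f\in B\setminus R_\nu$ of direction $L$.}
\end{equation}

\begin{lemma}\label{lem:two}
Let $\nu\ne\nu'$ be planar degrees, with $\nu$ rigid. Then $\sigma_\nu(A_{\nu',L})$ is the same for all directions $L$ at $\nu'$.
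\end{lemma}

\begin{proof}
Suppose that $A_1=A_{\nu',L_1}$ and $A_2=A_{\nu',L_2}$ satisfy $\sigma_\nu(A_1)\ne\sigma_\nu(A_2)$. Corollary~\ref{cor:common} gives $R_{\nu'}\subseteq A_1\cap A_2\subseteq R_\nu$. The fields $K_{\nu'}\subseteq K_\nu$ have the same transcendence degree and $K_{\nu'}$ is algebraically closed in $\Frac(B)$. They are therefore equal to the same field $K$, and $R_{\nu'}=R_\nu$.

Let $(K;u,v)$ be a chart of $\nu$, and let $(K;v_1,v_2)$ be a chart of $\nu'$ with $L_i=[v_i]$. Then $K[v_1,v_2]=K[u,v]$. As $v_i\in A_i\setminus R_\nu$, the leading form of $v_i$ with respect to $\nu$ lies in $K^*\ell_i^{\,d_i}$, where $d_i=\nu(v_i)\ge1$ and $\ell_1,\ell_2$ is a basis of $K\bar u\oplus K\bar v$. These two leading forms are algebraically independent over $K$. Hence $\nu$ is the weighted degree of $(K;v_1,v_2)$ with weights $d_1,d_2$, and $K[\bar u,\bar v]=K[\ell_1^{\,d_1},\ell_2^{\,d_2}]$. This forces $d_1=d_2=1$, so $\nu=\nu'$, a contradiction.
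\end{proof}

We denote the direction given by Lemma~\ref{lem:two} by $\sigma_\nu(\nu')$.

A \emph{test element} of $A\in\cA$ is a product $s$ of $n-1$ algebraically independent elements of $A$. The factors cannot all lie in a field of transcendence degree $n-2$, so $\nu(s)\ge1$ for every planar degree $\nu$. In particular, $s$ has direction $\sigma_\nu(A)$ at every rigid $\nu$.

\begin{lemma}\label{lem:monotone}
Let $s$ be a test element of $A\in\cA$, and let $\nu\neq\nu'$ be rigid planar degrees such that $\sigma_\nu(\nu')\ne\sigma_\nu(A)$. Then, with $L'=\sigma_{\nu'}(A)$,
\[
\nu(s)\le\delta_{\nu',L'}(s)<\nu'(s).
\]
\end{lemma}

\begin{proof}
The direction of $s$ at $\nu$ is different from $\sigma_\nu(\nu')=\sigma_\nu(A_{\nu',L'})$. The first inequality then follows from Proposition~\ref{prop:direction}\ref{dir2} and \eqref{eq:transl}. The second one is \eqref{eq:drop}.
\end{proof}

For $A,A'\in\cA$, we denote by $\Sigma(A,A')$ the set of all rigid planar degrees $\nu$ such that $\sigma_\nu(A)\ne\sigma_\nu(A')$.

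\begin{proposition}\label{prop:finite}
Let $A,A'\in\cA$, write $A'=B^\varphi$ and let $s$ be a test element of $A$.
\begin{enumerate}
\item\label{fin1} For each $\nu\in\Sigma(A,A')$, we have $1\le\nu(s)\le\deg_\varphi(s)$.
\item\label{fin2} If $\nu,\nu'\in\Sigma(A,A')$ are distinct and $\nu(s)\le\nu'(s)$, then $\sigma_\nu(\nu')\ne\sigma_\nu(A)$ and $\nu(s)<\nu'(s)$.
\end{enumerate}
In particular, the set $\Sigma(A,A')$ is finite.
\end{proposition}

\begin{proof}
\ref{fin1}: This is Proposition~\ref{prop:direction}\ref{dir2}, applied to $s$.

\ref{fin2}: Let $s'$ be a test element of $A'$. We apply Lemma~\ref{lem:monotone} four times. As $\nu'(s)<\nu(s)$ is false, we have $\sigma_{\nu'}(\nu)=\sigma_{\nu'}(A)$. This direction differs from $\sigma_{\nu'}(A')$, so $\nu'(s')<\nu(s')$. As $\nu(s')<\nu'(s')$ is then false, we have $\sigma_\nu(\nu')=\sigma_\nu(A')$. This direction differs from $\sigma_\nu(A)$, so $\nu(s)<\nu'(s)$.

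By \ref{fin1} and \ref{fin2}, the map $\nu\mapsto\nu(s)$ embeds $\Sigma(A,A')$ into a finite set of integers.
\end{proof}

\section{Homomorphisms to the integers}\label{sec:hom}

In this section we fix a rigid planar degree $\nu_0$ and a direction $L_0$ at $\nu_0$.

\subsection{A signed count}
Let $\cW$ be the orbit of the pair $(\nu_0,L_0)$ under $\Aut(B)$. For a rigid planar degree $\nu$ and $A\in\cA$, we set $\varepsilon_\nu(A)=1$ if $(\nu,\sigma_\nu(A))\in\cW$, and $\varepsilon_\nu(A)=0$ otherwise. For $A,A'\in\cA$, let
\[
\eta(A,A')=\sum_{\nu\text{ rigid}}\big(\varepsilon_\nu(A)-\varepsilon_\nu(A')\big)\in\ZZ .
\]
Only the elements of the finite set $\Sigma(A,A')$ contribute to this sum.

\begin{proposition}\label{prop:hom}
For $g\in\Aut(B)$, the integer $\chi_{\nu_0,L_0}(g)=\eta(gA,A)$ does not depend on $A\in\cA$, and $\chi_{\nu_0,L_0}\colon\Aut(B)\to\ZZ$ is a homomorphism. It vanishes on $g$ in each of the following cases:
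\begin{enumerate}
\item\label{ker1} $gA=A$ for some $A\in\cA$;
\item\label{ker2} $R_{\nu_0}$ contains no variable of $B$, and $gA\cap A$ contains a variable of $B$ for some $A\in\cA$.
\end{enumerate}
\end{proposition}

\begin{proof}
By construction, $\eta(A,A'')=\eta(A,A')+\eta(A',A'')$ and $\eta(gA,gA')=\eta(A,A')$. Hence
\[
\eta(gA',A')=\eta(gA',gA)+\eta(gA,A)+\eta(A,A')=\eta(gA,A),
\]
and $\eta(ghA,A)=\eta(ghA,gA)+\eta(gA,A)=\eta(hA,A)+\eta(gA,A)$. Case \ref{ker1} is clear. In case \ref{ker2}, the ring $R_\nu$ contains no variable for any $\nu$ in the orbit of $\nu_0$. Corollary~\ref{cor:common} gives $\sigma_\nu(gA)=\sigma_\nu(A)$ for all these $\nu$, so each term of $\eta(gA,A)$ is zero.
\end{proof}

\subsection{A lower bound for the dynamical degree}

\begin{definition}
The pair $(\nu_0,L_0)$ is \emph{steep} if $2\,\delta_{\nu_0,L_0}(f)\le\nu_0(f)$ for each $A\in\cA$ with $\sigma_{\nu_0}(A)=L_0$ and each $f\in A\setminus R_{\nu_0}$.
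\end{definition}

\begin{proposition}\label{prop:dyn}
If $(\nu_0,L_0)$ is steep, then $2^{\chi_{\nu_0,L_0}(g)}\le\lambda(g)$ for each $g\in\Aut(B)$. Moreover, $\chi_{\nu_0,L_0}(g)=0$ if $\lambda(g)=1$.
\end{proposition}

\begin{proof}
All pairs in $\cW$ are steep. Let $A=\kk[x_1,\ldots,x_{n-1}]$ and consider the test element $s=g(x_1\cdots x_{n-1})$ of $gA$. Let $\Sigma^+$ be the set of those $\nu\in\Sigma(gA,A)$ with $\varepsilon_\nu(gA)=1$, so that $\chi_{\nu_0,L_0}(g)\le|\Sigma^+|$. By Proposition~\ref{prop:finite}, the integers $\nu(s)$ for $\nu\in\Sigma^+$ are distinct, and lie between $1$ and $\deg_{x_n}(s)\le(n-1)\deg(g)$.

Let $\nu,\nu'\in\Sigma^+$ with $\nu(s)<\nu'(s)$, and let $L'=\sigma_{\nu'}(gA)$. Proposition~\ref{prop:finite}\ref{fin2}, Lemma~\ref{lem:monotone} and the steepness of $(\nu',L')$ give
\[
\nu(s)\le\delta_{\nu',L'}(s)\le\tfrac12\nu'(s).
\]
Consequently $2^{\chi_{\nu_0,L_0}(g)}\le2^{|\Sigma^+|}\le2(n-1)\deg(g)$. We apply this to $g^i$, take $i$-th roots and let $i$ go to infinity; this proves the inequality.

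For each $h\in\Aut(B)$ one has $\deg(h^{-1})\le\deg(h)^{n-1}$ \cite[Theorem~1.5]{BCW}. If $\lambda(g)=1$, we thus also have $\lambda(g^{-1})=1$, and the inequality for $g$ and $g^{-1}$ gives $\chi_{\nu_0,L_0}(g)=0$.
\end{proof}

\section{Rigid planar degrees that are positive on all variables}\label{sec:example}

\subsection{A fibration in planes}
Let $m=n-2\ge2$. We rename the coordinates $x_1,\ldots,x_n$ as $x,y,z,t_3,\ldots,t_m,w$; there is no $t_j$ if $n=4$. We define
\begin{gather*}
f_1=xz-y^2,\qquad r=x^3+yf_1,\qquad f_2=x^5+2x^2yf_1+zf_1^2,\\
f_j=f_{j-1}t_j+x^2\qquad(3\le j\le m),
\end{gather*}
and set
\[
R=\kk[f_1,\ldots,f_m],\qquad K=\Frac(R),\qquad c=f_1\cdots f_m,\qquad O=R[1/c].
\]
One checks that $xf_2=r^2+f_1^3$. We thus have
\begin{equation}\label{eq:inverse}
x=\frac{r^2+f_1^3}{f_2},\qquad y=\frac{r-x^3}{f_1},\qquad z=\frac{f_2-x^5-2x^2yf_1}{f_1^2},\qquad t_j=\frac{f_j-x^2}{f_{j-1}} .
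\end{equation}
This shows that $B[1/c]=O[r,w]$. In particular, the $n$ polynomials $f_1,\ldots,f_m,r,w$ are algebraically independent.

\begin{lemma}\label{lem:base}
The following hold:
\begin{enumerate}
\item\label{base1} $B\cap K=R$, and $R$ contains no variable of $B$.
\item\label{base2} Let $\fq$ be a prime ideal of $R$ of height one. If $B_\fq$ is a polynomial ring over $R_\fq$, then $B_\fq=R_\fq[r,w]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{base1}: We first prove that $f_jB\cap R=f_jR$ for each $j$. It suffices to give a substitution that sends $f_j$ to zero and the other $f_i$ to algebraically independent elements of a field. We use the following ones, where $\xi$ is a new indeterminate, the coordinates not mentioned are unchanged, and statements about $f_{j+1}$ are omitted if $j=m$.

For $j=1$, we set $z=y^2/x$. Then $f_1\mapsto0$ and $f_2\mapsto x^5$.

For $j=2$, we set $y=(x^3-\xi^3)/\xi^2$ and $z=(y^2-\xi^2)/x$. Then $f_1\mapsto-\xi^2$ and $r\mapsto\xi^3$, so $f_2\mapsto0$ and $f_3\mapsto x^2$.

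For $j\ge3$, we set $t_j=-x^2/f_{j-1}$. Then $f_j\mapsto0$ and $f_{j+1}\mapsto x^2$, while $f_1,f_2$ are unchanged. The elements $f_1,f_2,x$ are algebraically independent, since $r^2=xf_2-f_1^3$.

In each case, the images of the $f_i$ with $i\in\{1,2,j+1\}\setminus\{j\}$ are algebraically independent and involve none of $t_3,\ldots,t_m$. For each remaining $i\ne j$, we see by induction on $i$ that the image of $f_i$ has degree one in $t_i$ and involves no $t_l$ with $l>i$. This gives the desired independence.

Now let $b\in B\cap K$. As $B\subseteq O[r,w]$, we have $b\in O$. Choose a monomial $M$ in $f_1,\ldots,f_m$ of least degree with $Mb\in R$. If some $f_j$ occurs in $M$, then $Mb\in f_jB\cap R=f_jR$, against the minimality. So $M=1$ and $b\in R$.

Each $f_j$ vanishes to order at least two at the origin, so the differential of each element of $R$ vanishes there. The differential of a variable vanishes nowhere.

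\ref{base2}: By \eqref{eq:inverse}, we only need to exclude that $\fq=f_jR$ with $j\le2$ or $3\le j\le m-1$. In these cases, the residue field $\kappa$ of $\fq$ is the field of rational functions in the $f_i$ with $i\ne j$. In $B_\fq/\fq B_\fq$ we have
\[
x^5=f_2\quad(j=1),\qquad r^2=-f_1^3\quad(j=2),\qquad x^2=f_{j+1}\quad(3\le j\le m-1).
\]
The right-hand side is not a fifth power, respectively a square, in $\kappa$. Thus $B_\fq/\fq B_\fq$ is not a polynomial ring over $\kappa$, and $B_\fq$ is not a polynomial ring over $R_\fq$.
\end{proof}

\subsection{Rigidity}
Let $\cN$ be the infinite set of integers $N\ge2$ that are non-zero in $\kk$. For $N\in\cN$, we define
\[
p=1+c\in R\qquad\text{and}\qquad u=u_N=p^2r+w^N\in B .
\]
Since $K[u,w]=K[r,w]$, the triple $(K;u,w)$ is a chart of $B$. For $\theta\in\QQ$ with $1\le\theta<2$, we denote by $\nu_{N,\theta}$ its weighted degree in which $u$ has weight $\theta$ and $w$ has weight $1$. We write $\nu_N=\nu_{N,1}$ for the planar degree. By Lemma~\ref{lem:base}, the ring $R_{\nu_N}=R$ contains no variable.

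As $w^N=u-p^2r$, the $O$-module $B[1/c]=O[r,w]$ is spanned by the elements
\begin{equation}\label{eq:basis}
u^ir^jw^l,\qquad i,j\ge0,\quad0\le l<N .
\end{equation}
As $\theta<N$, the leading form of $r$ is $\bar r=-\bar w^N/p^2$. The leading form of $u^ir^jw^l$ therefore lies in $K^*\bar u^i\bar w^{Nj+l}$, and these monomials are pairwise distinct. Hence the elements \eqref{eq:basis} are an $O$-basis of $B[1/c]$, no cancellation of leading forms occurs in a $K$-linear combination of them, and their leading forms are an $O$-basis of the graded ring of $B[1/c]$. Since $c$ has degree zero, we obtain
\begin{equation}\label{eq:gr}
(\gr_{\nu_{N,\theta}}B)[1/c]\simeq O[U,X,W]/(p^2X+W^N),
\end{equation}
where $U,X,W$ correspond to $\bar u,\bar r,\bar w$.

\begin{proposition}\label{prop:rigid}
For $N\in\cN$ and rational $1\le\theta<2$, each exponential map of $\gr_{\nu_{N,\theta}}B$ fixes $R$ pointwise. In particular, $\nu_N$ is rigid.
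\end{proposition}

\begin{proof}
Let $\psi$ be a non-trivial exponential map of $D=\gr_{\nu_{N,\theta}}B$, and suppose that $p\notin D^\psi$. By Lemma~\ref{lem:classical}, the ring $D'=(D^\psi\setminus\{0\})^{-1}D$ is a polynomial ring in one variable over a field. The element $p$ is not a unit of $D'$, as it divides no non-zero element of $D^\psi$. Choose a maximal ideal of $D'$ containing $p$, and let $\fq$ be its intersection with $D$. Then $D_\fq$ is a discrete valuation ring.

As $p=1+c\in\fq$, we have $c\notin\fq$. So $D_\fq$ is a local ring of the hypersurface \eqref{eq:gr}, at a prime that contains $p$ and therefore $W$. The equation $p^2X+W^N$ lies in the square of the corresponding prime ideal of the regular ring $O[U,X,W]$. Hence $D_\fq$ is not regular, a contradiction.

We have shown that $f_1\cdots f_m=p-1\in D^\psi$. By Lemma~\ref{lem:classical}\ref{cl1}, each $f_j$ lies in $D^\psi$.
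\end{proof}

The weights $\theta>1$ are only needed for the next lemma, and thus only for Theorem~\ref{thm:hom}\ref{hom3}.

\begin{lemma}\label{lem:steep}
For each $N\in\cN$, the pair $(\nu_N,[w])$ is steep.
\end{lemma}

\begin{proof}
Let $A\in\cA$ with $\sigma_{\nu_N}(A)=[w]$, let $f\in A\setminus R$ and let $d=\nu_N(f)$. Then
\[
f=aw^d+\sum_{i+j<d}a_{ij}u^iw^j,\qquad a\in K^*,\ a_{ij}\in K .
\]
Suppose that $\deg_u(f)>d/2$. The number $\theta=\min\{(d-j)/i\mid i\ge1,\ a_{ij}\ne0\}$ then satisfies $1<\theta<2$, so $\theta=e_1/e_2$ with coprime integers $e_1>e_2\ge2$. The leading form of $f$ with respect to $\nu_{N,\theta}$ contains $\bar w^d$ and at least one other monomial. Over an algebraic closure $\overline K$ of $K$, it is therefore divisible by an irreducible polynomial $P=\bar w^{e_1}-\mu\bar u^{e_2}$ with $\mu\in\overline K^*$.

By Lemma~\ref{lem:homog} and Proposition~\ref{prop:rigid}, this leading form is fixed by a non-trivial $\overline K$-linear exponential map of $\overline K[\bar u,\bar w]$. Lemma~\ref{lem:classical}, applied over $\overline K$, gives $P\in\overline K[h]$ for a variable $h$. Being irreducible, $P$ has degree one in $h$ and is itself a variable. This is impossible, as $P$ is singular at the origin.
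\end{proof}

For $N\in\cN$, we now write $\chi_N=\chi_{\nu_N,[w]}\colon\Aut(B)\to\ZZ$.

\subsection{Automorphisms with non-zero count}\label{sec:alpha}
We fix a power $\tau=c^e$, with $e\ge1$, such that the $O[w]$-algebra map
\[
\varphi\colon B[1/c]\to B[1/c][T],\qquad r\mapsto r+\tau T,
\]
sends $B$ into $B[T]$. Each large $e$ is suitable.

If $n=4$, we can and do take $e=1$. Indeed, for $\tau=f_1f_2$ the formulas \eqref{eq:inverse} show that
\[
\varphi(x)=x+2rf_1T+f_1^2f_2T^2\qquad\text{and}\qquad\varphi(y)=y+f_2T-\frac{\varphi(x)^3-x^3}{f_1}
\]
lie in $B[T]$, and that $\varphi(z)\in B[T][1/f_1]$. As $\varphi(x)\varphi(z)=f_1+\varphi(y)^2$ and the prime element $f_1$ does not divide $\varphi(x)$, we also have $\varphi(z)\in B[T]$.

For $N\in\cN$ and $u=u_N$, we define
\begin{equation}\label{eq:new}
w_N=w+p\tau u,\qquad r_N=\frac{u-w_N^N+Np\tau\,w_N^{2N-1}}{p^2}.
\end{equation}
We have $\nu_N(w_N)=1$, and the directions $[w_N]$ and $[w]$ at $\nu_N$ are distinct.

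\begin{lemma}\label{lem:alpha}
There is $\alpha_N\in\Aut(B)$ that fixes $R$ pointwise and satisfies $\alpha_N(w)=w_N$ and $\alpha_N(r)=r_N$.
\end{lemma}

\begin{proof}
We first regard $p,\tau,r,w$ as indeterminates and set $\Lambda=\ZZ[p,\tau]$. Modulo $p^2\Lambda[r,w]$, we have
\[
u\equiv w^N,\qquad w_N^N\equiv w^N+Np\tau\,w^{2N-1},\qquad p\,w_N^{2N-1}\equiv p\,w^{2N-1},
\]
so $r_N\in\Lambda[r,w]$. Conversely, \eqref{eq:new} shows that $u$ and $w=w_N-p\tau u$ lie in $\Lambda[r_N,w_N]$. Modulo $p^2\Lambda[r_N,w_N]$, both $u$ and $w^N$ are congruent to $w_N^N-Np\tau\,w_N^{2N-1}$. Thus $r=(u-w^N)/p^2\in\Lambda[r_N,w_N]$. This proves that $(r,w)\mapsto(r_N,w_N)$ is a $\Lambda$-automorphism of $\Lambda[r,w]$. It is the identity modulo $\tau$, and so is its inverse.

By base change, we get an $O$-automorphism $\alpha_N$ of $B[1/c]=O[r,w]$ such that
\[
\alpha_N^{\pm1}(w)\in B\qquad\text{and}\qquad\alpha_N^{\pm1}(r)=r+\tau Q_\pm\quad\text{with }Q_\pm\in B .
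\]
Each coordinate $b$ of $B$ other than $w$ lies in $O[r]$, by \eqref{eq:inverse}. Hence $\alpha_N^{\pm1}(b)$ is the value of $\varphi(b)\in B[T]$ at $T=Q_\pm$, and belongs to $B$. So $\alpha_N(B)=B$.
\end{proof}

The automorphism $\alpha_N$ sends $A_{\nu_N,[w]}$ onto $A_{\nu_N,[w_N]}$. The next lemma shows that no automorphism can do this while fixing $\nu_N$.

\begin{lemma}\label{lem:orbits}
Let $M,N\in\cN$ and let $h\in\Aut(B)$ be such that $h\nu_M=\nu_N$. Then $M=N$, and the direction of $h(w)$ at $\nu_N$ is different from $[w_N]$.
\end{lemma}

\begin{proof}
As $R_{\nu_M}=R_{\nu_N}=R$, we have $h(R)=R$. Let $\fp$ be a prime ideal of $R$ of height one that contains $p$. Then $c\notin\fp$, so $O\subseteq R_\fp$ and
\[
B_\fp=R_\fp[r,w]=R_\fp[r_N,w_N].
\]
For $\fq=h^{-1}(\fp)$, the ring $B_\fq$ is thus a polynomial ring over $R_\fq$, and Lemma~\ref{lem:base}\ref{base2} gives $B_\fq=R_\fq[r,w]$. Applying $h$, we find
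\begin{equation}\label{eq:transport}
B_\fp=R_\fp[h(r),h(w)],\qquad\nu_N(h(r))=M,\qquad\nu_N(h(w))=1 .
\end{equation}

Write $u=u_N$. The basis \eqref{eq:basis} shows that each $f\in B$ with $\nu_N(f)<N$ lies in $R_\fp[u,w]$. This ring does not contain $r=(u-w^N)/p^2$, so \eqref{eq:transport} gives $M\ge N$. The same argument for $h^{-1}$ gives $M=N$.

Suppose that $h(w)$ has direction $[w_N]$. Then $h(w)=aw_N+b$ with $a\in K^*$ and $b\in K$. Both $h(w)$ and $w_N$ are members of a coordinate system of $B_\fp$ over $R_\fp$, so $a\in R_\fp^*$ and $b\in R_\fp$. Hence each of $h(r)$ and $r_N$ generates $B_\fp$ as a polynomial ring over $R_\fp[w_N]$, and
\[
h(r)=a'r_N+P(w_N)\qquad\text{with }a'\in R_\fp^*,\ P\in R_\fp[X].
\]
Now $\nu_N$ is also the total degree on $K[u,w_N]$, and $\nu_N(h(r))=N<2N-1$. The coefficient of $w_N^{2N-1}$ in $h(r)\in K[u,w_N]$ must therefore vanish. By \eqref{eq:new}, this coefficient lies in $a'N\tau/p+R_\fp$. It cannot vanish, because $a'N\tau$ is a unit of $R_\fp$ and $p\in\fp$.
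\end{proof}

\begin{proposition}\label{prop:value}
For $M,N\in\cN$, we have $\chi_M(\alpha_N)=-1$ if $M=N$, and $\chi_M(\alpha_N)=0$ otherwise.
\end{proposition}

\begin{proof}
Let $A=A_{\nu_N,[w]}=B\cap K[w]$, so that $\alpha_NA=B\cap K[w_N]=A_{\nu_N,[w_N]}$. By Lemma~\ref{lem:two}, these two rings have the same direction at each rigid planar degree other than $\nu_N$. With $\varepsilon$ defined by the orbit $\cW$ of $(\nu_M,[w])$, we thus have
\[
\chi_M(\alpha_N)=\varepsilon_{\nu_N}(\alpha_NA)-\varepsilon_{\nu_N}(A).
\]
The directions of $\alpha_NA$ and $A$ at $\nu_N$ are $[w_N]$ and $[w]$. By Lemma~\ref{lem:orbits}, the pair $(\nu_N,[w_N])$ never lies in $\cW$, and $(\nu_N,[w])$ lies in $\cW$ exactly when $M=N$.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:main}, \ref{thm:hom} and \ref{thm:explicit}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~$\ref{thm:hom}$]
Let $g\in\Aut(B)$ and $A=\kk[x_1,\ldots,x_{n-1}]$. The orbits of the $\nu_N$ are pairwise disjoint (Lemma~\ref{lem:orbits}) and $\Sigma(gA,A)$ is finite (Proposition~\ref{prop:finite}), so $\chi_N(g)=0$ for all but finitely many $N$. We obtain a homomorphism
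\[
\chi=(\chi_N)_{N\in\cN}\colon\Aut(B)\longrightarrow\bigoplus_{N\in\cN}\ZZ,
\]
which is surjective by Proposition~\ref{prop:value}.

In case \ref{hom1}, the ring $gA\cap A$ contains the variable $x_1$, so $\chi(g)=0$ by Lemma~\ref{lem:base}\ref{base1} and Proposition~\ref{prop:hom}\ref{ker2}. Case \ref{hom2} is Proposition~\ref{prop:hom}\ref{ker1}. Case \ref{hom3} follows from Lemma~\ref{lem:steep} and Proposition~\ref{prop:dyn}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
Recall that $w=x_n$, and let $A=\kk[x_2,\ldots,x_n]$. If $g$ fixes $w$, then $gA\cap A$ contains the variable $w$. If $g$ is affine, then $gA\cap A$ contains a polynomial of degree one, since $2(n-1)>n$. By Proposition~\ref{prop:hom}\ref{ker2}, the group $\Sh(\A^n)$ lies in the kernel of $\chi$. This kernel is a normal subgroup of infinite index.

It remains to see that $\Sh(\A^n)$ is not normal. Fix $N\in\cN$ and consider the subgroup
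\[
H=\{g\in\Aut(B)\mid\sigma_{\nu_N}(hgA)=\sigma_{\nu_N}(hA)\text{ for all }h\in\Aut(B)\}.
\]
By Corollary~\ref{cor:common}, it contains each $g$ such that $gA\cap A$ contains a variable, so $\Sh(\A^n)\subseteq H$. Taking $h=\mathrm{id}$, we see that $g(w)$ has direction $[w]$ at $\nu_N$ for each $g\in\Sh(\A^n)$.

Let $\beta\in\Aut(B)$ be obtained from the exponential map $\varphi$ of \S\ref{sec:alpha} by setting $T=w^2$; its inverse is obtained by setting $T=-w^2$. It fixes $w$, so $\beta\in\Sh(\A^n)$. The conjugate $\gamma=\alpha_N\beta\alpha_N^{-1}$ fixes $R$ and $w_N$, and sends $r_N$ to $r_N+\tau w_N^2$. Using \eqref{eq:new}, we find $\gamma(u_N)=u_N+p^2\tau w_N^2$ and then
\[
\gamma(w)=w-p^3\tau^2w_N^2 .
\]
This polynomial has direction $[w_N]\neq[w]$, so $\gamma\notin\Sh(\A^n)$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:explicit}$]
For $n=4$ we have $\tau=c$, so the given polynomial is $w_N=\alpha_N(w)$, which is a variable. Suppose that $g\in\Aut(B)$ sends one of the coordinates to $w_N$. For a suitable permutation $\pi$ of the coordinates, $\alpha_N^{-1}g\pi$ fixes $w$. Both $\pi$ and $\alpha_N^{-1}g\pi$ then lie in $\Sh(\A^4)$, whence $\chi(g)=\chi(\alpha_N)\ne0$.
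\end{proof}

\begin{remark}\label{rem:three}
The restriction $n\ge4$ is forced by our use of charts. For a chart of $\CC[x,y,z]$, the ring $R$ is factorially closed of transcendence degree one, so $R=\CC[f]$, where the general fibre of $f$ is an affine plane. Such an $f$ is a variable by Kaliman's theorem \cite{Kal}. Thus no planar degree on $\CC[x,y,z]$ is positive on all variables.
\end{remark}

\end{document}
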